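# Transcendental asymptotic behaviour of symbolic powers

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $I$ be a nonzero homogeneous ideal of $S=\mathbb C[X_0,\dots,X_N]$, and write $\alpha(I)$ for the least degree of a nonzero form in $I$. The symbolic power $I^{(k)}$ is the intersection of the ideals $I^kS_{\mathfrak p}\cap S$ over the minimal primes $\mathfrak p$ of $I$. The *Waldschmidt constant* of $I$ is
$$\widehat\alpha(I)=\lim_{k\to\infty}\frac{\alpha(I^{(k)})}{k}$$
(cf. [BH]).

This invariant has a geometric counterpart. If $L$ is an ample divisor and $M$ is any divisor on a nonsingular projective variety, the *pseudoeffective threshold* is
$$\tau(M;L)=\inf\{t\in\mathbb R\mid M+tL\text{ is pseudoeffective}\}.$$

The arithmetic nature of the corresponding limits for Castelnuovo–Mumford regularity is known. The limit of $\operatorname{reg}(I^k)/k$ is an integer ([CHT], [K]). For powers of an ideal sheaf the limit can be irrational, as Cutkosky showed in [C2]. Cutkosky, Ein and Lazarsfeld [CEL] identified it with a nef threshold, and so it is algebraic by the theorem of Campana and Peternell [CP]. For symbolic powers, Hà and Trung [HT] have shown that the regularity can grow quadratically.

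Less is known about the initial degree. Finding an irrational Waldschmidt constant is Problem 4.20 of [GS]. The recent proof of Nagata's conjecture ([O], [Te]) supplies the values $\sqrt r$. On a surface, $\tau(M;L)$ has degree at most two over $\mathbb Q$ (Proposition 2.2 of [KLM1]), and hence so does the Waldschmidt constant of a fat point scheme in $\mathbb P^2$. Volumes of divisors [KLM2] and dynamical degrees [BDJ] can be transcendental. We know of no transcendental Waldschmidt constant or pseudoeffective threshold in the literature.

We show that both occur in dimension three, the least dimension possible. Set
$$\theta=\cfrac{1}{15-\cfrac{1}{17-\cfrac{1}{19-\cdots}}}=\frac{75887\tan 1-118187}{5879\tan 1-9156}.$$
This number is transcendental. Theorem 10 gives reduced curves $C_1,C_2\subset\mathbb P^3$, with no common component, such that
$$\widehat\alpha\big(I_{C_1}^{(2)}\cap I_{C_2}\big)=37-\theta .$$
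Theorem 11 gives a radical ideal in seven variables with Waldschmidt constant $(41-\theta)/2$. Theorem 12 gives a nonsingular projective rational threefold with a transcendental pseudoeffective threshold. Thus the algebraicity theorem for the nef cone has no analogue for the pseudoeffective cone. It follows (Corollary 13) that the divisorial Zariski decomposition of a big integral divisor can have a transcendental coefficient. Irrational coefficients were first found in [C1].

As in [C1] and [C2], we intersect a rational line with the boundary of a cone of divisors. The new ingredient is the cone. We construct infinitely many coordinate systems on a rational threefold, each obtained from the previous one by two triangular birational substitutions. Each system misses exactly two members of a fixed set of prime divisors. The degrees of the substitutions grow linearly, and the classes of the missing divisors satisfy the recurrence of the spherical Bessel functions. The boundary of the effective cone is then given by Lambert's continued fraction for $\tan 1$.

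The gluing of affine charts in codimension one is modelled on the treatment of cluster varieties in [GHK]. The return of a missing divisor after further substitutions is the singularity confinement of [GRP], in the geometric form of [Ta].

We do not know whether a nonsingular curve in $\mathbb P^3$, or a finite set of points in a projective space, can have a transcendental Waldschmidt constant.

## 2. Preliminaries on valuations

Let $K=\mathbb C(y,z,u)$. A *chart* is a subring $\mathbb C[x_1,x_2,x_3]$ with quotient field $K$ such that $dx_1\wedge dx_2\wedge dx_3$ is a constant multiple of $dy\wedge dz\wedge du$. If $P$ is an irreducible element of a chart, the *divisor $P=0$* of that chart is the $P$-adic valuation of $K$. We write $v_G$ for the valuation of a divisor $G$. When a divisor $G$ is understood, $O(h)$ denotes an element of value at least $v_G(h)$. For rational functions of $y$ alone, $O(y^k)$ refers to $y=\infty$.

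Let $\mathbb C[x_1,x_2,x_3]$ be a chart, and let $g=Q/P$, where $P,Q\in\mathbb C[x_1,x_2]$, $P$ is irreducible and $P\nmid Q$. Then $\mathbb C[x_1,x_2,g-x_3]$ is a chart. The two charts agree after inverting $P$. So they have the same divisors, except that the divisor $P=0$ of the first is replaced by the divisor $P=0$ of the second.

**Lemma 1.** *Suppose that $G$ is a divisor of some chart, and that $v_G\ge0$ on a chart $\mathcal A$. Then $G$ is a divisor of $\mathcal A$.*

*Proof.* The birational map between the two affine spaces is regular at the generic point of $G$, and its Jacobian is a nonzero constant. It is therefore étale there. An étale birational morphism is an open immersion. ∎

**Lemma 2.** *With $g=Q/P$ as above, let $G$ be the divisor $P=0$ of $\mathbb C[x_1,x_2,g-x_3]$. Suppose that $0\ne F\in\mathbb C[x_1,x_2,x_3]$ has degree $r$ in $x_3$, with leading coefficient $F_r$. Then*
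$$r\le 2\operatorname{ord}_P(F_r)-v_G(F).$$

*Proof.* Extend $\operatorname{ord}_P$ to a valuation $v$ of an algebraic closure of $\mathbb C(x_1,x_2)$, and let $\beta_1,\dots,\beta_r$ be the roots of $F$. Gauss's lemma, applied in the variables $x_3$ and $g-x_3$, gives
$$0\le v(F_r)+\sum_i\min(0,v(\beta_i)),\qquad v_G(F)=v(F_r)+\sum_i\min(0,v(g-\beta_i)).$$
Since $v(g)=-1$, one of $v(\beta_i)$ and $v(g-\beta_i)$ is at most $-1$ for each $i$. Adding the two formulas gives $v_G(F)\le 2v(F_r)-r$. ∎

We will also use the values at $1$ of the spherical Bessel functions,
$$j_n=\frac1{2^{n+1}n!}\int_{-1}^1(1-t^2)^n\cos t\,dt .$$
We have $j_0=\sin1$ and $j_1=\sin1-\cos1$. Integration by parts and the obvious estimates give
$$j_{n-1}+j_{n+1}=(2n+1)j_n,\qquad 0<j_{n+1}<j_n\le\frac1{2^nn!}.\tag1$$
In particular $j_6=5879\sin1-9156\cos1$ and $j_7=75887\sin1-118187\cos1$. We define $\theta=j_7/j_6$; the continued fraction expansion will appear in the proof of Theorem 7. By (1), $(j_6,j_7)$ is obtained from $(\sin1,\cos1)$ by an invertible integer matrix. As $\tan1$ is transcendental by the Hermite–Lindemann theorem, so is $\theta$.

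## 3. Construction of a Sequence of Charts

Define pairs of integers by $(a_0,b_0)=(1,1)$, $(a_1,b_1)=(1,5)$, $(a_2,b_2)=(1,2)$ and
$$(a_{n+1},b_{n+1})=\sum_{k<n}(a_k,b_k)\qquad(n\ge2).$$
Let $s_n=b_n/a_n$. Then $s_0,s_1,s_2,s_3$ are $1,5,2,3$. For $n\ge2$, the pair $(a_{n+2},b_{n+2})$ is the sum of the two preceding pairs, so $s_{n+2}$ lies strictly between $s_n$ and $s_{n+1}$. Hence the $s_n$ are positive and distinct. Set
$$A_n=\frac{y^2-s_n}{a_n},\qquad B_n=\prod_{k<n}A_k,\qquad \kappa_n=\sum_{k<n}\frac1{A_k}.$$
The polynomial $B_n$ has $2n$ distinct roots. Since $1/A_k=a_ky^{-2}+b_ky^{-4}+O(y^{-6})$, we have
$$\kappa_n=\frac1{A_{n+1}}+O(y^{-6})\qquad(n\ge2).\tag2$$

A *pair of level $n\ge2$* consists of $R,N\in\mathbb C[y,1/B_n]$ satisfying the following conditions.

(a) $R$ is odd, $R=y^3+O(y)$, and $R$ has a simple pole at every root of $B_n$.

(b) $N$ is even, $N=O(1)$, and $N/R^2-\kappa_n$ is regular at every root of $B_n$.

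Thus $N$ has a triple pole at every root of $B_n$. Let $\rho$ be the sum of the principal parts of $N/R$ at these roots, and set
$$P(y,u)=B_n(u-R),\qquad f(y,u)=\frac N{u-R}+\rho+\kappa_nu .$$
The polynomial $P$ is irreducible, since it is linear in $u$ with coprime coefficients. The identity
$$f=\Big(\rho-\frac NR\Big)+\Big(\kappa_n-\frac N{R^2}\Big)u+\frac{Nu^2}{R^2(u-R)}$$
shows that $f$ has no pole along $B_n=0$. Hence $Pf$ is a polynomial, and it is not divisible by $P$.

The function $\varphi=f(y,0)=\rho-N/R$ is odd and vanishes at infinity. We define $m_1,m_3\in\mathbb C$ by the first of the formulas
$$\varphi=m_1y^{-1}+m_3y^{-3}+O(y^{-5}),\qquad f=\varphi+\kappa_nu+\frac{Nu}{R(u-R)}.\tag3$$

Primes will denote derivatives with respect to $y$. The objects attached to a pair $(\tilde R,\tilde N)$ are written $\tilde P,\tilde f,\tilde\varphi,\tilde m_i$, and similarly for other decorations.

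**Lemma 3.** *Let $(R,N)$ be a pair of level $n$, let $\eta\in\mathbb C^*$, and put $A=A_n$. Then*
$$\tilde R=R-\eta\frac{A'}A,\qquad \tilde N=N+\eta\Big(\frac RA\Big)'-\frac{\eta^2}2\Big(\frac{A'}{A^2}\Big)'$$
*is a pair of level $n+1$. Moreover $\tilde m_1-m_1$ and $\tilde m_3-m_3$ lie in $\mathbb Q\eta$.*

*Proof.* Condition (a), the parity of $\tilde N$ and the estimate $\tilde N=O(1)$ are immediate.

At a root of $B_n$, $\tilde R-R$ is regular and $\tilde N-N$ has at most a double pole. So $\tilde N/\tilde R^2-N/R^2$ is regular there. At a root of $A$, the leading terms of $\tilde N$ and $\tilde R^2$ are those of $\eta^2A'^2/A^3$ and $\eta^2A'^2/A^2$. So $\tilde N/\tilde R^2-1/A$ is regular there. This proves (b).

Now let $\Delta=\tilde N/\tilde R-N/R$. Then $\tilde\varphi-\varphi$ is the sum of the principal parts of $\Delta$ at the roots of $B_{n+1}$, minus $\Delta$. We have
$$\Delta=\frac{\tilde N-N}{\tilde R}+\eta\,\frac{A'}{A}\,\frac N{R\tilde R}.$$
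At infinity this is $\eta a_ny^{-3}+O(y^{-5})$.

At a root of $A_k$ with $k<n$, the first term has the principal part of $\eta R'/(AR)$, which is that of $-\eta A_k'/(AA_k)$. By (b), the second term has the principal part of $\eta A'/(AA_k)$.

At a root of $A$, put $\psi=A''/(2AA')-A'/A^2$. Direct calculation gives
$$\tilde N-\eta\psi\tilde R=N+\frac{\eta R'}A-\frac{\eta RA''}{2AA'},$$
which has at most a simple pole. Since $\tilde R$ has a simple pole, $\Delta$ has the principal part of $\eta\psi$.

So for each $k\le n$, the principal parts of $\Delta/\eta$ at the two roots of $A_k$ are those of an element of $\mathbb Q(y)$. Their sum lies in $\mathbb Q(y)$, and the lemma follows. ∎

**Lemma 4.** *Let $(\tilde R,\tilde N)$ be a pair of level $n+1$, where $n\ge2$, and let $\mu\in\mathbb C$. Then $(R^+,N^+)=(\tilde R+\mu y,\tilde N)$ is a pair of level $n+1$, and*
$$f^+(y,u+\mu y)=\tilde f(y,u),\qquad m_1^+=\tilde m_1-\mu(a_n+a_{n+1}),\qquad m_3^+=\tilde m_3-\mu(b_n+b_{n+1}).$$

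*Proof.* Adding $\mu y$ to $\tilde R$ does not change the principal parts of $\tilde N/\tilde R^2$ at the roots of $B_{n+1}$. So $(R^+,N^+)$ is a pair.

The difference $f^+(y,u+\mu y)-\tilde f(y,u)$ is a function of $y$ alone, lies in $\mathbb C[y,1/B_{n+1}]$, and vanishes at infinity. It has no pole along $B_{n+1}=0$, so it is zero. By (3),
$$\varphi^+=\tilde f(y,-\mu y)=\tilde\varphi-\mu y\kappa_{n+1}+O(y^{-5}).$$
Now apply (2) to $\kappa_{n+1}=\kappa_n+1/A_n$. ∎

A *state of level $n$* consists of the coordinates $y,z,u$ of a chart, a pair $(R,N)$ of level $n$, and a number $\eta\in\mathbb C$, such that $\eta,m_1,m_3$ are linearly independent over $\mathbb Q$.

States of level 2 exist. Take $R=y^3+B_2'/B_2$, and let $N$ be the sum of the principal parts of $\kappa_2R^2$ at the roots of $B_2$. This is a pair of level 2. Adding $\nu_0/A_0^2+\nu_1/A_1^2$ to $N$ preserves (b), and adds
$$\frac{\nu_0}{2s_0}(1,s_0)+\frac{\nu_1}{2s_1}(1,s_1)$$
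to $(m_1,m_3)$. We can therefore arrange that $(\eta,m_1,m_3)=(1,\sqrt[3]2,\sqrt[3]4)$.

Given a state of level $n$, put
$$\ell=zA_n(y)-u,$$
so that its chart is $\mathcal A=\mathbb C[y,z,u]=\mathbb C[y,z,\ell]$. We attach four divisors to the state.

- $E^\flat$ is the divisor $\ell=0$ of $\mathcal A$.
- $E$ is the divisor $\ell=0$ of $\mathbb C[y-\eta/\ell,\,z,\,\ell]$.
- $D^\flat$ is the divisor $P=0$ of $\mathcal A$.
- $D$ is the divisor $P=0$ of $\mathbb C[y,\,u,\,f-z]$.

We have $v_E(y)=-1$, $v_E(z)=0$ and $v_E(u)=-2$. We also have $v_D(z)=-1$, and every nonzero element of $\mathbb C(y)$ is a unit along $D$. In particular $D$ and $E$ are distinct, and neither is a divisor of $\mathcal A$. Let $\Sigma$ be the set consisting of $D$, $E$ and all the divisors of $\mathcal A$.

**Theorem 5.** *For every state of level $n$ there is a state of level $n+1$ whose divisors satisfy*
$$E^+=E^\flat,\qquad (D^+)^\flat=D,\qquad \Sigma^+=\Sigma .$$

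*Proof.* Put $A=A_n$, and take $(\tilde R,\tilde N)$ as in Lemma 3. Define
$$\tilde y=y-\frac\eta\ell,\qquad \tilde u=zA(\tilde y)-\ell,\qquad z^+=\tilde f(\tilde y,\tilde u)-z,$$
$$\mu=\frac{\tilde m_1}{a_{n+1}},\qquad y^+=\tilde y,\qquad u^+=\tilde u+\mu\tilde y,\qquad \eta^+=\frac{a_n\eta+\tilde m_3-s_{n+1}\tilde m_1}{a_{n+1}},$$
and take $(R^+,N^+)$ as in Lemma 4.

By Lemma 3, $\eta,\tilde m_1,\tilde m_3$ are linearly independent over $\mathbb Q$. By Lemma 4,
$$m_1^+=-\frac{a_n}{a_{n+1}}\tilde m_1,\qquad m_3^+\in\tilde m_3+\mathbb Q\tilde m_1 .$$
Hence $\eta^+,m_1^+,m_3^+$ are linearly independent, and we have a state of level $n+1$. In particular $\eta^+\ne0$.

*We first work along $D$.* Functions of one variable are evaluated at $y$ unless otherwise indicated. Since $z=N/(u-R)+O(1)$, we have
$$u=R+\frac Nz+O(z^{-2}),\qquad \tilde y-y=-\frac\eta{zA}-\frac{\eta R}{z^2A^2}+O(z^{-3}).$$
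By Taylor's formula,
$$\tilde u=u+z\big(A(\tilde y)-A\big)=\tilde R+\frac1z\Big(N-\frac{\eta A'R}{A^2}+\frac{\eta^2A''}{2A^2}\Big)+O(z^{-2}),$$
$$\tilde R(\tilde y)=\tilde R-\frac{\eta\tilde R'}{zA}+O(z^{-2}).$$
Subtracting, and substituting $\tilde R'=R'-\eta A''/A+\eta A'^2/A^2$, we obtain
$$\tilde u-\tilde R(\tilde y)=\frac{\tilde N}z+O(z^{-2}).$$
As $\tilde N\ne0$, it follows that $\tilde f(\tilde y,\tilde u)=z+O(1)$. So $\tilde y,\tilde u,z^+$ are regular along $D$, and $\tilde P(\tilde y,\tilde u)$ vanishes along $D$. By Lemma 1, $D$ is the divisor $\tilde P=0$ of
$$\mathbb C[\tilde y,\tilde u,z^+]=\mathbb C[y^+,z^+,u^+].$$
This is $(D^+)^\flat$, because $P^+(y^+,u^+)=\tilde P(\tilde y,\tilde u)$.

*We next work along $E^\flat$.* Functions of one variable are now evaluated at $\tilde y$. Here $\tilde y$ has a simple pole, and
$$\ell=-\frac{\eta}{\tilde y}+O(\tilde y^{-2}),\qquad \tilde u=O(\tilde y^2).$$
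By (3), $\tilde f(\tilde y,\tilde u)=\tilde\varphi+\kappa_{n+1}\tilde u+O(\tilde y^{-4})$. Since $z=(\tilde u+\ell)/A$ and $\kappa_{n+1}-1/A=\kappa_n$, formula (2) gives
$$z^+=\tilde\varphi+\frac{\tilde u}{A_{n+1}}-\frac\ell A+O(\tilde y^{-4}).$$
So $z^+$ is regular along $E^\flat$. Multiplying by $A_{n+1}$, we find
$$z^+A_{n+1}-\tilde u=\frac{\tilde m_1}{a_{n+1}}\,\tilde y+\frac{\tilde m_3-s_{n+1}\tilde m_1+a_n\eta}{a_{n+1}\,\tilde y}+O(\tilde y^{-2}).$$
That is,
$$\ell^+=z^+A_{n+1}-u^+=\frac{\eta^+}{y^+}+O\big((y^+)^{-2}\big).$$
Thus $\ell^+$ vanishes along $E^\flat$, and $y^+-\eta^+/\ell^+$ is regular. By Lemma 1, $E^\flat=E^+$.

*Finally we compare $\Sigma$ and $\Sigma^+$.* By Lemma 4, $f^+(y^+,u^+)-z^+=z$. So $D^+$ is the divisor $\tilde P=0$ of $\mathbb C[\tilde y,\tilde u,z]$. Consider the three charts
$$\mathbb C[y,z,\ell],\qquad \mathbb C[\tilde y,z,\ell]=\mathbb C[\tilde y,\tilde u,z],\qquad \mathbb C[\tilde y,\tilde u,z^+].$$
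Passing from the first to the second replaces $E^\flat=E^+$ by $E$. Passing from the second to the third replaces $D^+$ by $D$. Hence $\Sigma^+=\Sigma$. ∎

## 4. The Effective Cone

Fix a state of level 2 and apply Theorem 5 repeatedly. We obtain charts $\mathcal A_n$ and divisors $D_n,E_n$ for all $n\ge2$, with one and the same set $\Sigma$.

Let $\operatorname{Cl}(\Sigma)$ be the free abelian group on $\Sigma$ modulo the principal divisors $\sum_{G\in\Sigma}v_G(g)G$, $g\in K^*$. Since $\mathcal A_n$ is factorial with only constant units, $D_n$ and $E_n$ form a basis of $\operatorname{Cl}(\Sigma)$. The class $xE_n+wD_n$ is effective exactly when some nonzero $F\in\mathcal A_n$ has $-v_{E_n}(F)\le x$ and $-v_{D_n}(F)\le w$.

At level $n$ we have $v_D(\ell)=-1$ and $v_E(P)=-(2n+3)$. So the principal divisors of $\ell$ and $P$ give
$$D_n\sim E_n+E_n^\flat,\qquad D_n+D_n^\flat\sim(2n+3)E_n.\tag4$$
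By Theorem 5, $E_n^\flat=E_{n+1}$ and $D_{n+1}^\flat=D_n$. Hence
$$D_n\sim E_n+E_{n+1},\qquad E_n+E_{n+2}\sim(2n+3)E_{n+1}.\tag5$$
Comparison with (1) shows that there is a homomorphism
$$\gamma:\operatorname{Cl}(\Sigma)\to\mathbb R,\qquad \gamma(E_n)=j_n\ \text{ for all }n\ge2 .$$

**Lemma 6.** *Let $0\ne F\in\mathcal A_n$, and set $x=-v_{E_n}(F)$, $w=-v_{D_n}(F)$, $d=2n+3$. Let $r_z$ be the degree of $F$ in $z$ over $\mathbb C[y,u]$, and let $r_y$ be its degree in $y$ over $\mathbb C[z,\ell]$. Then*
$$r_y\le2r_z+x,\qquad (d-8)r_z\le2x+dw,$$
*and the total degree of $F$ in $y,z,u$ is at most $r_y+3r_z$.*

*Proof.* Using $zy^2=a_n(u+\ell)+s_nz$, write $F$ as a linear combination of distinct monomials $y^iz^ju^k\ell^h$, each having $j=0$ or $i\le1$. The maxima below are taken over the monomials that occur.

As a polynomial in $y$ over $\mathbb C[z,\ell]$, such a monomial has leading term $a_n^{-k}z^{j+k}\ell^hy^{i+2k}$. The exponents of this term determine the monomial, since $k=\min(j+k,\lfloor(i+2k)/2\rfloor)$. So there is no cancellation. Hence $r_y=\max(i+2k)$, and the leading coefficient of $F$ has degree at most $\max h$ in $\ell$.

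As a polynomial in $z$ over $\mathbb C[y,u]$, the monomial has leading term $y^iA_n^hu^kz^{j+h}$. In the same way, the exponents $i+2h$, $k$ and $j+h$ determine the monomial, so $r_z=\max(j+h)$. Give $y$ weight 1 and $u$ weight 2. Then the leading coefficient of $F$ in $z$ has weighted degree at most
$$\max(i+2k+2h)\le r_y+2r_z .$$
The bound on the total degree follows from the formulas for $r_y$ and $r_z$.

Lemma 2, applied to $E_n$, gives $r_y\le2r_z+x$. The polynomial $P$ has weighted degree $d$, so Lemma 2, applied to $D_n$, gives $r_z\le2(r_y+2r_z)/d+w$. Combining the two yields $dr_z\le8r_z+2x+dw$. ∎

**Theorem 7.**

1. *$\gamma$ is nonnegative on effective classes.*

2. *For $m\ge7$ there are integers $p_m\ge0$ and $q_m\ge1$, with $p_m/q_m\to\theta$, and polynomials $F_m\in\mathcal A_6$ such that*
$$v_{D_6}(F_m)=-q_m,\qquad v_{E_6}(F_m)=q_m+p_m .$$
*The degree of $F_m$ in $z$ is at most $2q_m$, and its total degree is at most $10q_m$.*

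*Proof.* Let $n\ge3$, so that $d=2n+3>8$. By Lemma 6,
$$0\le(d-8)(2r_z+x)\le(d-4)x+2dw .$$
This inequality persists when $x$ and $w$ are increased. So it holds for every effective class $xE_n+wD_n$.

Let $c$ be an effective class. By (5) there are integers $t_n$ such that, for all $n\ge3$,
$$c=t_nE_n-t_{n-1}E_{n+1}=(t_n+t_{n-1})E_n-t_{n-1}D_n .$$
The inequality becomes
$$(2n-1)t_n\ge(2n+7)t_{n-1}\qquad(n\ge3).$$
If $t_{n-1}>0$ for some $n\ge3$, then $t_n>t_{n-1}$, and $\gamma(c)=t_nj_n-t_{n-1}j_{n+1}>0$ by (1). Otherwise $t_n\le0$ for all $n\ge2$, and $|t_n|\le3|t_{n-1}|$. Then $t_nj_n-t_{n-1}j_{n+1}\to0$ by (1), so $\gamma(c)=0$. This proves 1.

For 2, write
$$E_m\sim q_mE_7-p_mE_6\sim q_mD_6-(q_m+p_m)E_6 .$$
Then $(p_7,q_7)=(0,1)$ and $(p_8,q_8)=(1,15)$, and both sequences satisfy the recurrence in (1). So they are increasing, and the $p_m/q_m$ are the convergents of the continued fraction in the Introduction. Applying $\gamma$ gives $q_mj_7-p_mj_6=j_m$, whence $p_m/q_m\to\theta$.

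The class of $E_m$ differs from those of $D_6$ and $E_6$, so $E_m$ is a divisor of $\mathcal A_6$. Let $F_m$ be its equation. It has the stated values. Lemma 6 with $d=15$ gives $7r_z\le13q_m$, so $r_z\le2q_m$ and $r_y\le4q_m$. The bound on the total degree follows. ∎

## 5. Construction of the Examples

From now on we use only the state of level 6, and we drop the index from $\mathcal A_6$, $D_6$ and $E_6$. Put
$$\xi=\frac{\gamma(D)}{\gamma(E)}=1+\theta ,$$
so that $1<\xi<2$. Let $T=\mathbb C[x_0,y,u,t]$ be a polynomial ring graded by the weights $1,1,2,15$.

**Lemma 8.** *There are six distinct homogeneous primes $\mathfrak p,\mathfrak p_1,\dots,\mathfrak p_5$ of height two in $T$, none containing $x_0$, with the following properties. Let $\mathfrak q=\mathfrak p_1\cap\dots\cap\mathfrak p_5$, and set $\mathfrak p^{(l)}=T$ for $l\le0$.*

1. *For all integers $k\ge0$ and $l$, every nonzero form in $\mathfrak q^{(k)}\cap\mathfrak p^{(l)}$ has degree at least $19k-(k-l)\xi$.*

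2. *For $m\ge7$, the ideal $\mathfrak q^{(2q_m)}\cap\mathfrak p^{(q_m)}$ contains a nonzero form of degree $37q_m-p_m$.*

*Proof.* Set
$$\Pi=(y^2+1)A_6(y),\qquad \Lambda=(y^2+1)u+\eta y,\qquad \zeta=\Pi z-\Lambda=(y^2+1)\ell-\eta y .$$
Identify $t$ with $P\zeta\in\mathcal A$. Then $\mathbb C[y,u,t]\subset\mathcal A$, and $P\Pi z=t+P\Lambda$ lies in $\mathbb C[y,u,t]$.

The residue field of $E$ is $\mathbb C(z,\tilde y)$, where $\tilde y=y-\eta/\ell$. Since $y^2\ell-\eta y=y\ell\tilde y$, the residue of $\zeta$ is $\eta\tilde y$. The residues of $u/y^2$ and $t/y^{15}$ are therefore nonzero constant multiples of $z$ and $\tilde y$. As these are algebraically independent, $-v_E$ is the weighted degree on $\mathbb C[y,u,t]$.

The polynomial $\Pi$ has four distinct roots. For each root $a$, let $G_a$ be the divisor $y=a$ of $\mathcal A$. The principal divisor of $y-a$ shows that $G_a\sim E$. Consider the following six prime ideals $(g,h)$ of $\mathbb C[y,u,t]$.

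| divisor | $g$ | $h$ | $h/g$ |
|---|---|---|---|
| $D$ | $P$ | $t-\Pi Pf$ | $-\Pi(f-z)-\Lambda$ |
| $D^\flat$ | $P$ | $t$ | $\Pi z-\Lambda$ |
| $G_a$ | $y-a$ | $t+P\Lambda$ | $P\Pi z/(y-a)$ |

They are distinct, because $P$ does not divide $\Pi\cdot(Pf)$. In each row, $g$ and $h$ have value 1 along the indicated divisor. The residue of $h/g$ is transcendental over the function field of the curve $g=h=0$, which is the function field of the plane curve $g=0$. Hence the valuation is the order of vanishing along the curve $g=h=0$.

Let $\mathfrak p$ be the homogenization of the first ideal, and let $\mathfrak p_1,\dots,\mathfrak p_5$ be the homogenizations of the other five.

Suppose that $\mathfrak q^{(k)}\cap\mathfrak p^{(l)}$ contains a nonzero form of degree $e$. Setting $x_0=1$ gives an element of $\mathcal A$ with $v_E\ge-e$, $v_D\ge l$, $v_{D^\flat}\ge k$ and $v_{G_a}\ge k$. Hence the class
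$$eE-lD-kD^\flat-k\sum_aG_a\sim(e-19k)E+(k-l)D$$
is effective. Here we have used $D^\flat\sim15E-D$, from (4). Statement 1 now follows from Theorem 7.

For 2, let $F=(P\Pi)^{2q_m}F_m$. Since $F_m$ has degree at most $2q_m$ in $z$, we have $F\in\mathbb C[y,u,t]$. Its value is $q_m$ along $D$, and at least $2q_m$ along $D^\flat$ and each $G_a$. Its weighted degree is
$$-v_E(F)=19\cdot2q_m-(q_m+p_m)=37q_m-p_m .$$
The homogenization of $F$ is the required form. ∎

**Lemma 9.** *Let $T'=\mathbb C[x_0,\dots,x_N]$ be graded by positive integer weights $w_i$, with $w_0=1$. Let $\mathfrak r_j$ be finitely many pairwise incomparable homogeneous primes not containing $x_0$, and let $e_j$ be positive integers. Then there is a graded inclusion of $T'$ in a standard graded ring $S=\mathbb C[X_0,\dots,X_N]$ with the following properties. Each $\mathfrak r_jS$ is radical, with all minimal primes of the height of $\mathfrak r_j$. For $I=\bigcap_j(\mathfrak r_jS)^{(e_j)}$ and all $k\geq1$,*
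$$\alpha(I^{(k)})=\alpha\Big(\bigcap_j\mathfrak r_j^{(ke_j)}\Big).$$

*Proof.* For $i\ge1$ choose $c_i\in\mathbb C$ such that $x_i-c_ix_0^{w_i}$ lies in none of the $\mathfrak r_j$. Substitute $x_0=X_0$ and $x_i=X_i^{w_i}+c_iX_0^{w_i}$. Then $S$ is a finite free $T'$-module, with a homogeneous basis containing 1. So $\alpha(JS)=\alpha(J)$ for every nonzero homogeneous ideal $J$ of $T'$.

By the choice of the $c_i$, the extension is étale at every prime lying over one of the $\mathfrak r_j$. By flatness, the associated primes of $\mathfrak r_j^{(e)}S$ are the primes lying over $\mathfrak r_j$. Hence $\mathfrak r_jS$ is radical, and $\mathfrak r_j^{(e)}S=(\mathfrak r_jS)^{(e)}$. Flat extension commutes with finite intersections, so $I^{(k)}=\big(\bigcap_j\mathfrak r_j^{(ke_j)}\big)S$. ∎

**Theorem 10.** *There are reduced curves $C_1,C_2\subset\mathbb P^3$, with no common component, such that*
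$$\widehat\alpha\big(I_{C_1}^{(2)}\cap I_{C_2}\big)=37-\theta .$$
*In particular, this Waldschmidt constant is transcendental.*

*Proof.* Apply Lemma 9 to the six primes of Lemma 8. Let $C_1$ and $C_2$ be defined by $\mathfrak qS$ and $\mathfrak pS$. The constant is the limit of $\alpha(\mathfrak q^{(2k)}\cap\mathfrak p^{(k)})/k$. By statement 1 of Lemma 8, every term is at least $38-\xi=37-\theta$. By statement 2, the term with $k=q_m$ is at most $37-p_m/q_m$, which tends to $37-\theta$. ∎

**Theorem 11.** *There is a homogeneous radical ideal $I\subset\mathbb C[X_0,\dots,X_6]$ with*
$$\widehat\alpha(I)=\frac{41-\theta}2 .$$

*Proof.* Adjoin to $T$ variables $t_1,t_2,t_3$ of weights $2,1,1$, and let
$$J=(\mathfrak q)\cap(\mathfrak p,t_1)\cap(t_1,t_2)\cap(t_1,t_3)\cap(t_2,t_3).$$
This is an intersection of nine pairwise incomparable primes, none containing $x_0$. By Lemma 9 it suffices to compute the limit of $\alpha(J^{(k)})/k$.

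The ideal $J^{(k)}$ is spanned by the elements $Ft_1^{e_1}t_2^{e_2}t_3^{e_3}$, where $F\in\mathfrak q^{(k)}\cap\mathfrak p^{(k-e_1)}$ is a form and $e_i+e_j\ge k$ for $i\ne j$. By Lemma 8, the degree of such an element is at least
$$19k+(2-\xi)e_1+e_2+e_3=19k+\Big(1-\frac\xi2\Big)\big[(e_1+e_2)+(e_1+e_3)\big]+\frac\xi2(e_2+e_3).$$
Since $0<\xi<2$, this is at least $(21-\xi/2)k=(41-\theta)k/2$.

Conversely, take $k=2q_m$ and $e_1=e_2=e_3=q_m$. Lemma 8 gives an element of $J^{(k)}$ of degree $41q_m-p_m$. ∎

**Theorem 12.** *There are a nonsingular projective rational threefold $X$, an ample divisor $L$ and a divisor $M$ on $X$, both integral, such that $\tau(M;L)$ is a transcendental number in $(0,1)$.*

*Proof.* Regard $\operatorname{Spec}\mathcal A$ as the complement of a plane $H$ in $\mathbb P^3$. Choose a sequence of blow-ups $\pi:X\to\mathbb P^3$, with centres over $H$, such that $X$ is nonsingular and $D$ and $E$ are divisors on $X$. Let $Z$ be obtained from $\pi^*H$ by deleting the components $D$ and $E$. Then $\Sigma$ is the set of prime divisors of $X$ not contained in $Z$.

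Deleting the components of $Z$ gives a homomorphism $\operatorname{Pic}(X)\to\operatorname{Cl}(\Sigma)$. As $X$ is rational, $\gamma$ induces a linear form on $N^1(X)_{\mathbb R}$. By Theorem 7 this form is nonnegative on the pseudoeffective cone.

Since $F_m$ has total degree at most $10q_m$, the divisor $q_mD-(q_m+p_m)E+10q_mZ$ is linearly equivalent to an effective divisor. Hence $D-\xi E+10Z$ is pseudoeffective.

Subtracting a suitable exceptional divisor from a large multiple of $\pi^*H$, we obtain an ample divisor
$$L=\lambda_1D+\lambda_2E+Z_1,$$
where $\lambda_1,\lambda_2$ are positive integers and $Z_1$ is effective and supported on $Z$. Set
$$M=D-2E+10(1+\lambda_1)Z,\qquad \tau=\frac{2-\xi}{\lambda_1\xi+\lambda_2}.$$
Then $\tau$ is transcendental and $0<\tau<1$. For $t<\tau$ we have $\gamma(M+tL)<0$, so $M+tL$ is not pseudoeffective. On the other hand,
$$M+\tau L=(1+\tau\lambda_1)(D-\xi E+10Z)+10(1-\tau)\lambda_1Z+\tau Z_1$$
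is pseudoeffective. Thus $\tau(M;L)=\tau$. ∎

Our last example uses the projective bundle construction of [C1]. For a big divisor $\Theta$ and a prime divisor $\Gamma$, let $\sigma_\Gamma(\Theta)$ be the limit of $1/k$ times the multiplicity of $\Gamma$ in the fixed part of $|k\Theta|$. This is the coefficient of $\Gamma$ in the negative part of the divisorial Zariski decomposition of $\Theta$ (cf. [N]).

**Corollary 13.** *There is a nonsingular projective rational fourfold with a big integral divisor $\Theta$ and a prime divisor $\Gamma$ such that $\sigma_\Gamma(\Theta)$ is transcendental.*

*Proof.* Let $\Theta$ be the tautological divisor on $\mathbb P(\mathcal O_X(M)\oplus\mathcal O_X(M+L))$, and let $\Gamma$ be the section given by the quotient $\mathcal O_X(M)$. Then
$$H^0(k\Theta)=\bigoplus_{i=0}^kH^0(X,kM+iL),$$
and the nonzero sections in the $i$th summand vanish to order exactly $i$ along $\Gamma$. The divisor $M+tL$ is big for $t>\tau$, and is not pseudoeffective for $t<\tau$. Since $0<\tau<1$, the divisor $\Theta$ is big and $\sigma_\Gamma(\Theta)=\tau$. ∎
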